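\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{definition*}{Definition}

\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\T}{\mathbb{T}}
\newcommand{\Id}{\mathrm{Id}}\newcommand{\rot}{\mathrm{rot}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title[Torus diffeomorphisms without periodic points]
{Conservative torus diffeomorphisms without periodic points
at the onset of chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
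We prove that for every Diophantine vector $\alpha\in\R^2$, the kicked Harper
family of mean rotation vector $\alpha$ contains uncountably many maps that
have no periodic point and are not smoothly conjugate to a translation. They
can be chosen on the frontier of the set of linearizable parameters, or on the
frontier of the set of chaotic parameters. The phenomenon survives small
perturbations of this two-parameter family. The proof makes no use of
approximation by conjugation. It combines rotation theory with Sierpi\'nski's
theorem on continua.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Denote by $\lambda$ the Lebesgue measure of $\T^2=\R^2/\Z^2$. What can a smooth
$\lambda$-preserving diffeomorphism, isotopic to the identity, look like when it
has no periodic point? Classical examples are found among the translations
$R_\alpha:z\mapsto z+\alpha$, the skew products
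\[
(x,y)\mapsto(x+\alpha_1,\ y+\alpha_2+\psi(x)),
\]
the time one maps of area preserving flows without singular point, and the maps
given by the approximation by conjugation method of Anosov and Katok
\cite{AK,FK}. The last of these can be very far from a translation: see
\cite{WZ}, and \cite{WYZ} for mixing examples.

Le Calvez \cite{LC} has classified the conservative homeomorphisms of closed
orientable surfaces that have finitely many periodic points, with the aim of
understanding how far such examples account for all of them. The area
preserving case on the torus is due to Addas-Zanata and Tal \cite{AT}. In this
classification the maps we are interested in form a single case, the one where
the rotation set is a point or a segment that contains no rational point. The
classification does not say how much such a map must resemble a translation, or
whether the wild examples can be met in an ordinary family of maps.

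Both questions involve the arithmetic of the \emph{mean rotation vector}
\[
\alpha=\int_{\T^2}(f-\Id)\,d\lambda\in\R^2
\]
of a lift $f$, which does not change under Hamiltonian perturbations. The vector
$\alpha$ is \emph{totally irrational} if $k\cdot\alpha\notin\Z$ for every
$k\in\Z^2\setminus\{0\}$. It is \emph{Diophantine} if there exist
$\gamma,\tau>0$ such that
\[
\mathrm{dist}(k\cdot\alpha,\Z)\geq\gamma|k|^{-\tau}
\quad\text{for every }k\in\Z^2\setminus\{0\}.
\]
Almost every vector is Diophantine. Let us call a diffeomorphism
\emph{linearizable} if it is $C^\infty$-conjugate to a translation.

When $\alpha$ is Diophantine, the classical examples give nothing new. The skew
products are linearized by Fourier series, and the flows by a theorem of
Kolmogorov \cite{Ko}. The constructions of \cite{FK,WZ,WYZ} use non Diophantine
vectors. Moreover, KAM theory shows that every smooth $\lambda$-preserving map
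of mean rotation vector $\alpha$ that is close enough to $R_\alpha$ is
linearizable. On the circle, Herman and Yoccoz \cite{H1,Y} removed the closeness
assumption from the analogous statement. On the torus, Herman \cite{H2} showed
that it cannot be removed for general diffeomorphisms, but his examples do not
preserve the area. This leads to the following definition.

\begin{definition*}
A smooth $\lambda$-preserving diffeomorphism of $\T^2$, isotopic to the
identity, is \emph{exotic} if it has no periodic point and is not linearizable.
It is \emph{chaotic} if its rotation set has non empty interior.
\end{definition*}

A chaotic map has periodic points of arbitrarily large period (Franks \cite{F})
and positive topological entropy (Llibre and MacKay \cite{LM}). An exotic map
has zero entropy, by Katok's theorem \cite{Kat}. We will show that, for every
Diophantine vector, exotic maps occur in one of the most familiar families of
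conservative maps, and that they cannot be removed by perturbing the family.

\subsection{The kicked Harper family}

Fix $\alpha=(\alpha_1,\alpha_2)$. For $(a,b)\in\R^2$, the \emph{kicked Harper
map} of mean rotation vector $\alpha$ is the map $f_{a,b}:(x,y)\mapsto(x',y')$,
where
\[
y'=y+\alpha_2+b\sin(2\pi x),\qquad x'=x+\alpha_1+a\sin(2\pi y').
\]
It preserves $\lambda$ and extends to a holomorphic automorphism of
$\mathbb{C}^2$. Write $L$ for the set of parameters $(a,b)$ such that $f_{a,b}$
is linearizable, and $C$ for the set of parameters such that it is chaotic. If
$\alpha$ is Diophantine, these sets are open and disjoint. Our main result is
the following.

\begin{theorem}\label{th:harper}
Let $\alpha\in\R^2$ be a Diophantine vector and let $\eta>0$. Then:
\begin{enumerate}
\item the frontier of $L$ contains a Cantor set of parameters
$(a,b)\in(0,\eta)\times(1/\eta,+\infty)$ such that $f_{a,b}$ is exotic;
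\item the frontier of $C$ also contains such a Cantor set.
\end{enumerate}
\end{theorem}

So, for no Diophantine mean rotation vector does the absence of periodic points
force linearizability, even for entire area preserving maps. By (1), the smooth
conjugacy with $R_\alpha$ can be lost without any periodic orbit being created.
By (2), the region of rotational chaos reaches maps that have no periodic orbit
at all. We will also see that there is an integer $r=r(\alpha)$ such that these
maps are not $C^r$-conjugate to a translation.

\begin{remark*}
The theorem does not assert that these maps are pseudo-rotations. Their rotation
set is either $\{\alpha\}$ or a segment that contains $\alpha$ and no rational
point. Our argument does not decide between the two. The second case would give
a counterexample to the Franks--Misiurewicz conjecture \cite{FM} inside the
Harper family; see \cite{WZ} for a mention of Avila's counterexample to this
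conjecture. Nor do we decide whether the maps are topologically conjugate to
$R_\alpha$.
\end{remark*}

The set $C$ was studied by J\"ager, Koropecki and Tal \cite{JKT} in the case
$\alpha=0$, where every map of the family has fixed points. The loss of
quasi-periodicity in families of torus maps has been explored numerically, for
example in \cite{BGKM,SM}.

\subsection{Other families}

The sine function plays no special role. If $\varphi,\psi:\T\to\R$ are
continuous and have zero mean, define $f[\varphi,\psi]:(x,y)\mapsto(x',y')$ by
\[
y'=y+\alpha_2+\psi(x),\qquad x'=x+\alpha_1+\varphi(y').
\]
This composition of two shears preserves $\lambda$ and has mean rotation vector
$\alpha$. For $\ell>0$, set
\[
\osc_\ell(\psi)=\min_{x\in\R}\Big(\max_{[x,x+\ell]}\psi-\min_{[x,x+\ell]}\psi\Big).
\]
Consider two continuous paths $(\varphi_a)_{a\in[0,1]}$ and $(\psi_b)_{b\geq0}$
in the space of $C^\infty$ functions on $\T$ with zero mean. We say that they
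form an \emph{admissible pair} if:
\begin{itemize}
\item $\varphi_0=0$, and $\varphi_a$ is not identically zero for $a>0$;
\item $\lim_{b\to+\infty}\osc_\ell(\psi_b)=+\infty$ for every $\ell>0$.
\end{itemize}
Denote by $\cD_\alpha$ the set of lifts with mean rotation vector $\alpha$ of
smooth $\lambda$-preserving diffeomorphisms isotopic to the identity. We give
it the $C^r$ distance, where $r=r(\alpha)$ is the integer of
Theorem~\ref{th:KAM} below.

\begin{theorem}\label{th:general}
Let $\alpha$ be Diophantine and let $(\varphi_a),(\psi_b)$ be an admissible
pair. There exist $b_0\geq0$ and a continuous function
$\varepsilon:[b_0,+\infty)\to(0,+\infty)$ with the following property. Let
$(g_{a,b})$ be any continuous family in $\cD_\alpha$, indexed by
$\Sigma=[0,1]\times[b_0,+\infty)$, such that
\[
\|g_{a,b}-f[\varphi_a,\psi_b]\|_{C^r}\leq\varepsilon(b)
\quad\text{for every }(a,b)\in\Sigma .
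\]
Let $Z$ be the frontier in $\Sigma$ of the set of linearizable parameters, or of
the set of chaotic parameters. Then, for every $B\geq b_0$, the set $Z$ contains
a Cantor set of parameters $(a,b)\in(0,1)\times[B,+\infty)$ such that $g_{a,b}$
is exotic.
\end{theorem}

The maps $g_{a,b}$ need not be compositions of shears. The theorem says that the
exotic maps of a given Diophantine mean rotation vector are met by every member
of an open set of two-parameter families, for the strong Whitney topology. In
this sense they have codimension at most two.

\begin{corollary}\label{cor:examples}
\leavevmode
\begin{enumerate}
\item For every Diophantine $\alpha\in\R^2$, there exists an exotic
diffeomorphism of mean rotation vector $\alpha$ that is a birational
transformation of the real algebraic surface $\mathbb S^1\times\mathbb S^1$,
without real indeterminacy point.
\item For every $d\geq2$ and every Diophantine $\omega\in\R^d$, there exists an
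entire volume preserving diffeomorphism of $\T^d$, symplectic if $d$ is even,
that has mean rotation vector $\omega$, has no periodic point and is not
linearizable.
\end{enumerate}
\end{corollary}

Theorem~\ref{th:general} rests on two propositions about homeomorphisms. Denote
by $\cH_\alpha$ the analogue of $\cD_\alpha$ for $\lambda$-preserving
homeomorphisms, with the uniform distance. The word \emph{chaotic} keeps the same
meaning.

\begin{proposition}\label{prop:continuum}
Let $\alpha$ be totally irrational, let $(g_t)_{t\in\Sigma}$ be a continuous
family in $\cH_\alpha$ indexed by $\Sigma=[0,1]\times[B,+\infty)$, and let $Z$
be a closed subset of $\Sigma$. Suppose that:
\begin{enumerate}
\item $Z$ meets every path of $\Sigma$ that joins the side $a=0$ to the side
$a=1$;
\item $g_t$ is not chaotic if $t\in Z$;
\item for every $v\in\Q^2$, the set of $t\in Z$ such that $g_t$ has a periodic
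point of rotation vector $v$ is bounded.
\end{enumerate}
Then $Z$ contains a Cantor set of parameters $t$ such that $g_t$ has no periodic
point.
\end{proposition}

\begin{proposition}\label{prop:shears}
Let $\alpha$ be totally irrational, let $\varphi,\psi:\T\to\R$ be continuous
with zero mean, and let $\kappa>0$. If
\[
\min\varphi\leq-\kappa,\qquad\max\varphi\geq\kappa,\qquad
\osc_{\kappa/4}(\psi)\geq3,
\]
then $f[\varphi,\psi]$ is chaotic.
\end{proposition}

\subsection{Plan of the article}

Section~\ref{s:prelim} collects the known results that we use.
Proposition~\ref{prop:continuum} is proved in Section~\ref{s:nochaos}. The idea
is the following. Area preservation forces the rotation set to contain $\alpha$,
which lies on no rational line. So a map that is not chaotic has at most one
rational rotation vector. The non chaotic maps that have periodic points are
therefore divided into countably many pairwise disjoint closed sets, and by
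Sierpi\'nski's theorem no continuum can be covered by such sets unless it lies
in one of them. This is comparable to the way irrational rotation numbers appear
between the locking intervals of a family of circle maps. Here, however, no
continuous rotation number is available, and the mean rotation vector does not
move.

Proposition~\ref{prop:shears} is proved in Section~\ref{s:shears}, by an
argument in the spirit of the anti-integrable limit of Aubry and Abramovici
\cite{AA}. A related fact for $\alpha=0$ appears in \cite{JKT}. The theorems and
the corollary are deduced in Section~\ref{s:smooth}.

Some natural questions are left open, besides those of the remark above. Do the
frontiers of $L$ and $C$ coincide? Are the exotic parameters dense in these
frontiers, so that a typical path leaves $L$ through an exotic map? Our proof
uses the non compactness of the parameter strip. Is there also an open set of
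families indexed by a compact square, all of which contain exotic maps?

\section{Definitions, notations and preliminaries}\label{s:prelim}

\subsection{Rotation sets}

Let $\cH$ be the group of homeomorphisms of $\R^2$ that commute with the integer
translations, with the uniform distance. Its elements preserve the orientation.
They are the lifts of the homeomorphisms of $\T^2$ isotopic to the identity. When
we speak of invariant measures, periodic points or conjugacies for $f\in\cH$, we
refer to the induced map of $\T^2$, unless the plane is mentioned.

The \emph{rotation vector} of an invariant Borel probability measure $\mu$ is
$\int(f-\Id)\,d\mu$. The \emph{rotation set} $\rot(f)$ is the set of all these
vectors. It is compact and convex \cite{MZ1}. A periodic point, lifted to a
point $z$ such that $f^q(z)=z+p$ with $p\in\Z^2$ and $q\geq1$, has
\emph{rotation vector} $p/q$, and $p/q\in\rot(f)$. By definition,
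$\alpha\in\rot(f)$ for every $f\in\cH_\alpha$.

If $h=\Id+u\in\cH$, then
\[
h(f(z))-h(z)=f(z)-z+u(f(z))-u(z).
\]
So the rotation vector of $h_*\mu$ for $h\circ f\circ h^{-1}$ equals the
rotation vector of $\mu$ for $f$.

Misiurewicz and Ziemian \cite{MZ2} proved that $f\mapsto\rot(f)$ is continuous,
for the Hausdorff distance, at every $f\in\cH$ whose rotation set has non empty
interior. We will use this in the following form.

\begin{theorem}\label{th:MZ}
The set $\cC$ of chaotic elements of $\cH_\alpha$ is open in $\cH_\alpha$.
\end{theorem}

\subsection{Linearizable maps}

We first normalize the conjugacies. The next lemma will be needed in every
dimension.

\begin{lemma}\label{l:normalize}
Let $f$ be a volume preserving diffeomorphism of $\R^d$ that commutes with the
integer translations and has mean rotation vector $\omega$. Suppose that the
induced map of $\T^d$ is $C^k$-conjugate to a translation, where
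$1\leq k\leq\infty$. Then there exists a $C^k$ diffeomorphism $h$ of $\R^d$,
commuting with the integer translations, such that $h\circ f=h+\omega$.
\end{lemma}

\begin{proof}
Lift the conjugacy to $H=A+U$, where $A\in\mathrm{GL}(d,\Z)$ and $U$ is
periodic. There exists $\omega'\in\R^d$ such that $H\circ f=H+\omega'$, which
means that
\[
A(f-\Id)+U\circ f-U=\omega'.
\]
Integrating over $\T^d$ gives $A\omega=\omega'$. So $h=A^{-1}\circ H$ is as
required.
\end{proof}

The local linearization theorem of Arnold and Moser will be used in the version
proved by Karaliolios \cite{Kar}.

\begin{theorem}\label{th:KAM}
Let $\alpha\in\R^2$ be Diophantine. There exist an integer $r\geq1$ and
$\varepsilon_0>0$ such that every $C^\infty$ diffeomorphism $f\in\cH$ satisfying
$\|f-R_\alpha\|_{C^r}<\varepsilon_0$ and $\alpha\in\rot(f)$ is
$C^\infty$-conjugate to $R_\alpha$.
\end{theorem}

\begin{proposition}\label{prop:L}
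Let $\alpha$ be Diophantine and let $\cL$ be the set of linearizable elements of
$\cD_\alpha$. Then:
\begin{enumerate}
\item $\cL$ is open in $\cD_\alpha$, and contains every element of $\cD_\alpha$
that is $C^r$-conjugate to a translation;
\item $\cL\cap\cC=\emptyset$;
\item $f[0,\psi]\in\cL$ for every smooth function $\psi$ with zero mean.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $f\in\cD_\alpha$ is $C^r$-conjugate to a translation. By
Lemma~\ref{l:normalize}, there exists a $C^r$ diffeomorphism $h\in\cH$ such that
$h\circ f\circ h^{-1}=R_\alpha$. Approximating $h$ in the $C^r$ topology, we find
a $C^\infty$ diffeomorphism $h_1\in\cH$ such that
\[
\|h_1\circ f\circ h_1^{-1}-R_\alpha\|_{C^r}<\varepsilon_0 .
\]
The same inequality holds with $f$ replaced by any $g\in\cD_\alpha$ close enough
to $f$. The rotation set of $h_1\circ g\circ h_1^{-1}$ is equal to $\rot(g)$, so
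it contains $\alpha$. By Theorem~\ref{th:KAM}, $g$ is linearizable. This
proves~(1).

By Lemma~\ref{l:normalize}, the rotation set of an element of $\cL$ is
$\{\alpha\}$, which gives~(2).

To prove (3), note that $\alpha_1$ is a Diophantine number. So the equation
$u(x+\alpha_1)-u(x)=\psi(x)$ has a smooth periodic solution $u$, given by its
Fourier series. The map $h(x,y)=(x,y-u(x))$ satisfies
$h\circ f[0,\psi]=R_\alpha\circ h$.
\end{proof}

\subsection{Continua}

A \emph{continuum} is a non empty compact connected metric space. The following
is Sierpi\'nski's theorem (\cite{Si}, see also \cite[Theorem 6.1.27]{E}).

\begin{theorem}\label{th:Sierpinski}
If a continuum is the union of countably many pairwise disjoint closed subsets,
then exactly one of these subsets is non empty.
\end{theorem}

We also need a version for a half strip of a classical crossing property of
rectangles. Let $\Sigma=[0,1]\times[B,+\infty)$. Its one point compactification
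$\hat\Sigma=\Sigma\cup\{\infty\}$ is a compact metrizable space.

\begin{lemma}\label{l:crossing}
Let $Z$ be a closed subset of $\Sigma$ that meets every path joining the side
$a=0$ to the side $a=1$. Then $Z\cup\{\infty\}$ contains a continuum that
contains $\infty$ and meets $[0,1]\times\{B\}$.
\end{lemma}

\begin{proof}
For $n\geq1$, divide $[0,1]\times[B,B+n]$ into $N\times N$ equal closed
rectangles of diameter less than $1/n$. Colour a rectangle black if it meets
$Z$, and white otherwise. By the Hex theorem \cite{G}, either a connected union
of white rectangles joins the sides $a=0$ and $a=1$, or a connected union of
black rectangles joins the sides $b=B$ and $b=B+n$. The first case would give a
path that avoids $Z$. So there exists a continuum $K_n$, contained in the
$1/n$-neighborhood of $Z$, that meets the sides $b=B$ and $b=B+n$.

A subsequence of $(K_n)_{n\geq1}$ converges, for the Hausdorff topology of
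$\hat\Sigma$, to a continuum $K$. It contains $\infty$ and meets
$[0,1]\times\{B\}$. It is contained in $Z\cup\{\infty\}$ because $Z$ is closed.
\end{proof}

\section{Families of non chaotic homeomorphisms}\label{s:nochaos}

In this section $\alpha$ is totally irrational, and we prove
Proposition~\ref{prop:continuum}. For $v\in\Q^2$, let $\cP_v$ be the set of
elements of $\cH_\alpha$ that have a periodic point of rotation vector $v$. An
element of $\cH_\alpha$ has a periodic point if and only if it belongs to one of
these sets.

\begin{lemma}\label{l:closed}
The set $\cP_v$ is closed in $\cH_\alpha$.
\end{lemma}

\begin{proof}
The point is to bound the period. Let $q$ be the smallest positive integer such
that $p=qv$ belongs to $\Z^2$. If $f\in\cP_v$, there exist $z\in\R^2$ and
$n\geq1$ such that $nv\in\Z^2$ and $f^n(z)=z+nv$. The integer $n$ is a multiple
of $q$, so $z$ is a periodic point of the plane homeomorphism
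$G:w\mapsto f^q(w)-p$.

By a theorem of Brouwer (see \cite{Fa}), an orientation preserving homeomorphism
of the plane that has a periodic point has a fixed point. So $G$ has a fixed
point. Conversely, a fixed point of $G$ projects onto a periodic point of
rotation vector $v$. Consequently, $\cP_v$ is the set of zeros of the continuous
function
\[
f\mapsto\min_{w\in[0,1]^2}|f^q(w)-w-p|. \qedhere
\]
\end{proof}

\begin{lemma}\label{l:disjoint}
If $v$ and $v'$ are distinct elements of $\Q^2$, then
$\cP_v\cap\cP_{v'}\subset\cC$.
\end{lemma}

\begin{proof}
If $f\in\cP_v\cap\cP_{v'}$, the convex set $\rot(f)$ contains $v$, $v'$ and
$\alpha$. The line through $v$ and $v'$ has an equation $k\cdot z=m$, where
$k\in\Z^2\setminus\{0\}$ and $m\in\Z$. It does not contain $\alpha$, because
$\alpha$ is totally irrational. So $\rot(f)$ contains a non degenerate triangle.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:continuum}]
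By hypothesis (1) and Lemma~\ref{l:crossing}, there exists a continuum
$K\subset Z\cup\{\infty\}$ that contains $\infty$ and at least one other point.
For $v\in\Q^2$, set
\[
K_v=\{t\in K\setminus\{\infty\}\ \vert\ g_t\in\cP_v\}.
\]
This set is closed in $\Sigma$ by Lemma~\ref{l:closed}, and bounded by
hypothesis (3). So it is compact. By hypothesis (2) and Lemma~\ref{l:disjoint},
the sets $K_v$ are pairwise disjoint. Define
\[
A=K\setminus\Big(\{\infty\}\cup\bigcup_{v\in\Q^2}K_v\Big).
\]
This is the set of $t\in K\setminus\{\infty\}$ such that $g_t$ has no periodic
point.

Suppose that $A$ is finite or countable. Then the set $\{\infty\}$, the sets
$K_v$ and the singletons of $A$ form a countable cover of $K$ by pairwise
disjoint closed sets. At least two of them are non empty, because $K$ is not
reduced to $\infty$. This contradicts Theorem~\ref{th:Sierpinski}.

So $A$ is uncountable. As it is a $G_\delta$ subset of a compact metric space,
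it contains a Cantor set.
\end{proof}

\section{Compositions of two shears}\label{s:shears}

We now prove Proposition~\ref{prop:shears}, and then check that the families
given by admissible pairs have the properties needed to apply
Proposition~\ref{prop:continuum}.

We will use the Poincar\'e--Miranda theorem (see \cite{Ku}). Let
$G_1,\dots,G_n$ be continuous functions on a product of $n$ compact intervals.
If, for every $j$, the function $G_j$ is non positive when the $j$-th coordinate
is at one end of its interval and non negative when it is at the other end, then
the $G_j$ have a common zero.

\begin{proof}[Proof of Proposition~\ref{prop:shears}]
Write $f=f[\varphi,\psi]$. Fix a rational number $p/q$, with $q\geq1$, such that
$|p/q-\alpha_1|\leq\kappa/2$. We will find a periodic point whose rotation
vector has first coordinate $p/q$. As there are infinitely many possible choices
of $p/q$, the proposition will follow from Lemma~\ref{l:disjoint}.

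Choose $y^-,y^+\in[0,1]$ such that $\varphi(y^-)\leq-\kappa$ and
$\varphi(y^+)\geq\kappa$. Let $J$ be the interval with ends $y^-$ and $y^+$. For
every $i\in\{0,\dots,q-1\}$, choose
\[
x_i^-,\,x_i^+\in[ip/q,\ ip/q+\kappa/4]\quad\text{such that}\quad
\psi(x_i^+)-\psi(x_i^-)\geq3,
\]
and let $I_i$ be the interval with ends $x_i^-$ and $x_i^+$. There exists an
integer $m_i$ such that
\begin{equation}\label{eq:m}
\alpha_2+\psi(x_i^-)+1\leq m_i\leq\alpha_2+\psi(x_i^+)-1,
\end{equation}
because the two bounds differ by at least $1$.

Consider the product of intervals formed by the sequences
$(x_i,y_i)_{0\leq i<q}$ with $x_i\in I_i$ and $y_i\in J$. Set $x_q=x_0+p$ and
$y_q=y_0$. For $0\leq i<q$, define
\[
E_i=x_i+\alpha_1+\varphi(y_{i+1})-x_{i+1},\qquad
F_i=y_i+\alpha_2+\psi(x_i)-m_i-y_{i+1}.
\]
We have $|x_{i+1}-x_i-p/q|\leq\kappa/4$, and so
$|x_i+\alpha_1-x_{i+1}|\leq3\kappa/4$. Therefore $E_i<0$ when $y_{i+1}=y^-$, and
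$E_i>0$ when $y_{i+1}=y^+$. We also have $|y_i-y_{i+1}|\leq1$. By \eqref{eq:m},
it follows that $F_i\leq0$ when $x_i=x_i^-$, and $F_i\geq0$ when $x_i=x_i^+$.

Each of the $2q$ coordinates is associated in this way with exactly one of the
$2q$ functions. By the Poincar\'e--Miranda theorem, these functions have a
common zero. As $\varphi$ is $1$-periodic, the equations $E_i=F_i=0$ mean that
\[
f(x_i,y_i)=(x_{i+1},\,y_{i+1}+m_i).
\]
Since $f$ commutes with the integer translations, we obtain
\[
f^q(x_0,y_0)=(x_0,y_0)+(p,\ m_0+\dots+m_{q-1}). \qedhere
\]
\end{proof}

\begin{lemma}\label{l:admissible}
Let $\alpha$ be totally irrational and let $(\varphi_a),(\psi_b)$ be an
admissible pair.
\begin{enumerate}
\item For every $a_*\in(0,1]$, there exists $b_*\geq0$ such that
$f[\varphi_a,\psi_b]\in\cC$ for every $a\in[a_*,1]$ and every $b\geq b_*$.
\item For every $v\in\Q^2$, there exists $b_*\geq0$ such that
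$f[\varphi_a,\psi_b]\notin\cP_v\setminus\cC$ for every $a\in[0,1]$ and every
$b\geq b_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a>0$, the function $\varphi_a$ has zero mean and is not identically zero, so
it takes both signs. By compactness, there exists $\kappa>0$ such that
$\min\varphi_a\leq-\kappa$ and $\max\varphi_a\geq\kappa$ for every
$a\in[a_*,1]$. If $b$ is large enough, then $\osc_{\kappa/4}(\psi_b)\geq3$. So
(1) follows from Proposition~\ref{prop:shears}.

To prove (2), write $v=(v_1,v_2)$ and note that $v_1\neq\alpha_1$. Since
$\varphi_0=0$, there exists $a_*\in(0,1]$ such that
$\max|\varphi_a|<|v_1-\alpha_1|$ for every $a\leq a_*$. The horizontal
displacement of $f[\varphi_a,\psi_b]$ differs from $\alpha_1$ by at most
$\max|\varphi_a|$. So, if $a\leq a_*$, this map does not belong to $\cP_v$,
whatever the value of $b$. If $a\geq a_*$ and $b$ is large enough, it belongs to
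$\cC$ by (1).
\end{proof}

\section{Exotic diffeomorphisms}\label{s:smooth}

From now on $\alpha$ is Diophantine. It remains to prove the two theorems and
the corollary stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{th:general}]
Write $F_{a,b}=f[\varphi_a,\psi_b]$. By Proposition~\ref{prop:L}, the map
$F_{0,b}$ belongs to $\cL$ for every $b$. By Lemma~\ref{l:admissible}\,(1),
there exists $b_0$ such that $F_{1,b}\in\cC$ for every $b\geq b_0$.

Let $(v_n)_{n\geq1}$ be an enumeration of $\Q^2$, and set
$\mathcal N_n=\cP_{v_n}\setminus\cC$. This set is closed in $\cH_\alpha$, by
Lemma~\ref{l:closed} and Theorem~\ref{th:MZ}. By
Lemma~\ref{l:admissible}\,(2), we can choose $b_n\geq b_0+n$ such that
$F_{a,b}\notin\mathcal N_n$ for every $a\in[0,1]$ and every $b\geq b_n$.

For $b\geq b_0$, let $\delta(b)$ be the minimum of $1$ and of the following
numbers:
\begin{itemize}
\item the $C^r$ distance from $F_{0,b}$ to $\cD_\alpha\setminus\cL$;
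\item the uniform distance from $F_{1,b}$ to $\cH_\alpha\setminus\cC$;
\item the uniform distances from $F_{a,b}$ to $\mathcal N_n$, for $a\in[0,1]$
and for the integers $n\geq1$ such that $b_n\leq b$.
\end{itemize}
These are distances from points to closed sets that do not contain them, and
only finitely many integers $n$ are involved when $b$ stays in a compact
interval. So $\delta$ has a positive lower bound on every compact interval.
Choose a continuous function $\varepsilon$ such that $0<\varepsilon<\delta$.

Let $(g_{a,b})$ be a family as in the statement. The choice of $\varepsilon$
gives
\begin{equation}\label{eq:robust}
g_{0,b}\in\cL,\qquad g_{1,b}\in\cC,\qquad
g_{a,b}\notin\mathcal N_n\ \text{ if }b\geq b_n .
\end{equation}
The sets
\[
U=\{t\in\Sigma\ \vert\ g_t\in\cL\},\qquad V=\{t\in\Sigma\ \vert\ g_t\in\cC\}
\]
are open in $\Sigma$ and disjoint, by Proposition~\ref{prop:L} and
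Theorem~\ref{th:MZ}. By \eqref{eq:robust}, $U$ contains the side $a=0$ and $V$
contains the side $a=1$.

Let $Z$ be the frontier in $\Sigma$ of $U$ or of $V$. In both cases $Z$ is
disjoint from $U\cup V$, and in particular $Z\subset(0,1)\times[b_0,+\infty)$.
Fix $B\geq b_0$. The set $Z\cap\{b\geq B\}$ satisfies the three hypotheses of
Proposition~\ref{prop:continuum}:
\begin{enumerate}
\item a path that joins the side $a=0$ to the side $a=1$ goes from $U$ to $V$,
so it meets the frontiers of both sets;
\item $Z$ is disjoint from $V$;
\item if $(a,b)\in Z$ and $g_{a,b}\in\cP_{v_n}$, then $g_{a,b}\in\mathcal N_n$,
and so $b<b_n$ by \eqref{eq:robust}.
\end{enumerate}
Therefore $Z\cap\{b\geq B\}$ contains a Cantor set of parameters $t$ such that
$g_t$ has no periodic point. These maps are not linearizable, because $Z$ is
disjoint from $U$. So they are exotic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:harper}]
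Set $\varphi_a(y)=a\eta\sin(2\pi y)$ and $\psi_b(x)=b\sin(2\pi x)$. For every
$\ell>0$, the oscillation of $\psi_1$ on $[x,x+\ell]$ is a continuous, periodic
and positive function of $x$. So $\osc_\ell(\psi_b)=b\,\osc_\ell(\psi_1)$ tends
to $+\infty$ with $b$, and the pair is admissible.

We have $f[\varphi_a,\psi_b]=f_{a\eta,b}$. Apply Theorem~\ref{th:general} to
this family itself, with $B>\max(b_0,1/\eta)$. To conclude, note that a point of
the frontier of $L$ or of $C$ relative to the strip $[0,\eta]\times[b_0,+\infty)$
also belongs to the frontier of that set in $\R^2$.
\end{proof}

By Proposition~\ref{prop:L}\,(1), none of these maps is $C^r$-conjugate to a
translation, as announced in the introduction.

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
For $t\in[0,1]$, define
\[
\theta_t(x)=\frac1\pi\arctan\big(t\sin(2\pi x)\big).
\]
This function is odd, so it has zero mean. It satisfies $|\theta_t|\leq1/4$ and
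\[
e^{2i\pi\theta_t(x)}=\frac{1+it\sin(2\pi x)}{1-it\sin(2\pi x)} .
\]
Set $\varphi_a=\theta_a$ and
$\psi_b=\lfloor b\rfloor\,\theta_1+\theta_{b-\lfloor b\rfloor}$. The path
$(\psi_b)$ is continuous because $\theta_0=0$. The function $\theta_1$ is
constant on no interval, and
$\osc_\ell(\psi_b)\geq\lfloor b\rfloor\osc_\ell(\theta_1)-1/2$. So the pair is
admissible.

The functions $e^{2i\pi\varphi_a}$ and $e^{2i\pi\psi_b}$ are rational functions
of the cosine and the sine, with no pole on the circle. So the two shears that
compose $f[\varphi_a,\psi_b]$, and their inverses, are given by rational
functions with no pole on $\mathbb S^1\times\mathbb S^1$. Assertion (1) now
follows from Theorem~\ref{th:general}.

To prove (2), write $\omega=(\alpha,\beta)\in\R^2\times\R^{d-2}$. The vector
$\alpha$ is Diophantine, so there is an exotic Harper map $f$ of mean rotation
vector $\alpha$. The map $F=f\times R_\beta$ is entire, preserves the volume,
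and is symplectic if $d$ is even. It has mean rotation vector $\omega$ and no
periodic point.

Suppose that $F$ is linearizable. By Lemma~\ref{l:normalize}, there exists a
smooth diffeomorphism $H=\Id+W$, with $W$ periodic, such that
$H\circ F=H+\omega$. In particular $F$ is minimal on $\T^d$, and so $f$ is
minimal on $\T^2$. Let $u:\T^2\to\R^2$ be the mean over $\T^{d-2}$ of the first
two coordinates of $W$. Averaging the conjugacy equation shows that $h=\Id+u$
satisfies $h\circ f=h+\alpha$.

As $\det Df=1$, the continuous function $\det Dh$ is invariant by $f$, and so it
is constant. The map $h$ has degree one, so this constant is $1$. Thus $h$
induces a covering of $\T^2$ of degree one, that is, a diffeomorphism. This
contradicts the fact that $f$ is not linearizable.
\end{proof}

\end{document}
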